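\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dd}{\partial}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Zero modes of a smooth periodic magnetic Schr\"odinger operator on a flat cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

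\begin{abstract}
\noindent We construct smooth periodic vector and scalar potentials on the flat cylinder $\R\times\TT^2$ for which the lowest band of the Schr\"odinger operator is a single point. Thus the absolute continuity theorem for periodic Schr\"odinger operators in cylinders does not extend to magnetic operators, and a band function of a smooth periodic magnetic Schr\"odinger operator in $\R^3$ can be constant along a line.
\end{abstract}

\section{Introduction}

A quantum particle in a periodic medium normally has no square integrable stationary states. Magnetic fields provide the best known exception. In the plane, a periodic field with nonzero flux through the elementary cell gives the Pauli operator infinitely many zero modes \cite{AC,DN}. If the vector potential is itself periodic then the flux vanishes, and this topological reason for zero modes disappears. Geyler and \v{S}\v{t}ov\'{\i}\v{c}ek \cite{GS} proved that they may occur nevertheless. Their example is a lattice of Aharonov--Bohm solenoids with fluxes $\theta$ and $-\theta$, whose vector potential is periodic but has poles. This raises the question whether a periodic vector potential can bind a particle without the help of singularities.

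We show that it can, on the cylinder $\R\times\TT^2$ with the flat metric. We construct real $C^\infty$ periodic potentials $A$ and $V$ such that the operator $(-i\nabla-A)^2+V$ is nonnegative and zero is an isolated eigenvalue of infinite multiplicity (Theorem~\ref{thm:main}). For $A=0$ this is impossible \cite{KF}. To our knowledge, this is the first example of an eigenvalue of a scalar Schr\"odinger operator with a flat metric and smooth periodic potentials. In one more dimension the potential $V$ is not needed (Corollary~\ref{cor:main}).

The zero mode is assembled from wave packets, which we call carriers. The magnetic field increases the kinetic momentum of a packet along the cylinder, so each packet can hand over to another one with a larger rate of decay. The sum of the packets solves the equation up to a small error. The main difficulty is to remove this error by a potential that is \emph{periodic}, since a correction designed for one period acts in all the others as well. We overcome it by adding to $A$ weak circularly polarized waves, each tuned to packets of one direction. A rapidly oscillating potential then acts, to leading order, only on the packets selected by the matching wave. All this is done at one end of the cylinder. Self-adjointness takes care of the other end.

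Section~\ref{sec:hist} reviews earlier work, and Section~\ref{sec:op} contains the statements. In Section~\ref{sec:pot} we define the unperturbed operator, and in Section~\ref{sec:loc} we solve its equation locally. The carriers are constructed in Section~\ref{sec:car}. Section~\ref{sec:elim}, the central part of the paper, treats the linearized problem. The proof is completed in Section~\ref{sec:zero}. Two auxiliary results are proved in the appendices.

\section{Comments on the history and the background of the problem}
\label{sec:hist}

Thomas \cite{Th} proved the absence of eigenvalues for periodic operators $-\Delta+V$ by continuing the quasi-momentum into the complex domain. In dimension two the result holds also with a regular periodic vector potential and metric, in the plane as well as in periodic strips; see \cite{BS,SS}. For smooth periodic vector potentials in $\R^d$, $d\ge3$, it is due to Sobolev \cite{So}; see \cite{Dan} for weaker assumptions. These proofs in $\R^d$ choose the direction of the complex quasi-momentum according to $A$. On a cylinder $\R\times M$ only one direction is available.

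Kachkovskii and Filonov \cite{KF} proved absolute continuity for $-\Delta+V$ on cylinders with an arbitrary smooth compact cross-section; see also \cite{KU}. With a vector potential, the estimate of Thomas survives if $A$ is small. Friedlander's method \cite{Fr} allows general smooth coefficients but needs a reflection symmetry; it was extended to periodic fields with rational flux in \cite{FS}. Our theorem shows that on a cylinder some restriction of this kind is necessary.

The known periodic operators with eigenvalues rely on a nonzero flux or a twisted geometry \cite{DN,KOS}, on singular potentials \cite{GS}, or on the failure of unique continuation for non-Lipschitz metrics \cite{Fil}. None of these features is present here. We do not settle the conjecture on smooth periodic metrics in the whole space (\cite[Conjecture 6.13]{Ku}; see \cite{FH} for a generic result), nor the case of nonzero flux in $\R^3$.

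Several ideas in the proof come from elsewhere. Passing from one decaying wave to a faster one is the method of Pli\'s \cite{Pl} and Meshkov \cite{Me}; see \cite{KLP} for a recent version. The coefficients in those constructions are not periodic. Our carriers are quasimodes of H\"ormander's type \cite{Ho,DSZ}, and Appendix~\ref{app:A} is his $L^2$ method for the $\bar\dd$ equation. Removing a vector potential by solving a $\bar\dd$ equation is standard in inverse problems \cite{Sun} and is used in \cite{So}. Introducing counterterms and showing afterwards that they vanish is a device of KAM theory \cite{Mo}.

\section{The Schr\"odinger operator on a flat cylinder}
\label{sec:op}

Let $\Xi=\R\times\TT^2$, $\TT^2=\R^2/(2\pi\Z)^2$, with coordinates $x\in\R$ and $y\in\TT^2$. Put $D_x=-i\dd_x$ and $D=-i\nabla_y$. For real smooth functions $A=(A_0,A_\perp)$ and $V$, periodic in $x$ with a period $\ell$, the operator
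$$
H(A,V)=(D_x-A_0)^2+(D-A_\perp)^2+V
$$
is self-adjoint on $H^2(\Xi)$. We denote its band functions by $E_1(k)\le E_2(k)\le\ldots$, $k\in\R$.

\begin{thm}\label{thm:main}
There exist $\ell>0$ and real $\ell$-periodic potentials $A,V\in C^\infty(\Xi)$ such that $E_1(k)=0$ for all $k$ and $\inf E_2>0$. Thus $H(A,V)\ge0$, and zero is an isolated eigenvalue of infinite multiplicity. One of the zero modes satisfies
$$
\int_{x>r}|u|^2\,dx\,dy\le\exp(-cr^2/\ln^6r)
$$
for some $c>0$ and all large $r$.
\end{thm}

\begin{cor}\label{cor:main}
{\rm(a)} There is a Schr\"odinger operator in $\R^3$ with smooth triply periodic $A$ and $V$ whose first band function is constant on a straight line.

{\rm(b)} On $\R\times\TT^{d-1}$ there is an operator $(-i\nabla-A)^2+V$ with smooth periodic potentials and an eigenvalue, for every $d\ge3$. For $d\ge4$ one can take $V=0$.
\end{cor}

\begin{proof}
For (a), lift the potentials to $\R^3$ and set the transversal quasi-momentum equal to zero. For (b), consider functions that do not depend on the additional variables. If $d\ge4$, choose $C$ with $V+C>0$ and replace $V$ by the additional component $\sqrt{V+C}$ of the vector potential. Then $C$ is an eigenvalue.
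\end{proof}

\section{The unperturbed operator}
\label{sec:pot}

\subsection{Parameters and weights}

The parameters are fixed in the following order: large exponents $C_1$, $C_2$; a large integer $N_0$; a small $\epsilon>0$; a finite set $\cF\subset\Z^2$; large numbers $\Delta$, $B\in\N$ and $K$; finally, a large integer $L$. We set
$$
\ell=2\pi L,\qquad T=L^{1/10},\qquad j_0=[L^2/(512N_0)],
$$
and change $K$ by less than $1$ so that $\ell/K$ is an integer.

The symbol $o(1)$ refers to $L\to\infty$. Constants $C,c>0$ do not depend on $L$, and $C_n$ depends in addition on an order $n$ of differentiation. An exponent $C$ in a power such as $\Lambda^C$ or $M^C$ may depend on $C_1,C_2$, but not on $N_0$ or the later parameters. We write $\br{d}=1+|d|$.

Let $X$ be the first point of $T+K\N$ with $X\ge2^{j_0+1}$, and let $X'=X+j_0^4$. The intended rate of decay, or \emph{slope}, is the continuous function $\tau$ defined by
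$$
\tau(x)=x/2\quad(T/2\le x\le X),\qquad
\tau'(x)=j^{-6}\quad(x>X,\ 2^j\le\tau<2^{j+1}).
$$
The part of $x>X$ where $2^j\le\tau<2^{j+1}$ is called the $j$th \emph{block}. We attach to it the number $\Lambda_j=je^{\epsilon L^2}$. Put
$$
\phi_0(x)=\frac{x^2}2+\frac14\ln(1+x^2),\qquad
\phi_1(x)=\phi_0(T)+\int_T^x\tau .
$$
Let $\phi$ equal $0$ for $x\le0$, $\phi_0$ on $[0,T]$, and $\phi_1$ for $x\ge T$. On $[T/2,3T]$ we have $\phi=\min(\phi_0,\phi_1)$, so an error there may be estimated with either weight. Finally, let $\sigma(x)=\tau(\max(x,T))$ and
$$
\varpi(x)=e^{-x/L}\quad(x<0),\qquad
\varpi(x)=\max\big\{\Lambda_{j_0}^{-C_2},\,e^{-(x-X+\sqrt K)_+}\big\}\quad(x\ge0).
$$
Errors are measured in the spaces $Y_s$ with the norms
$$
\|f\|_s=\|\sigma^s\varpi e^{\phi}f\|_{L^2(\Xi)},\qquad s\ge10 .
$$

\subsection{Carriers and colours}

We shall use the vectors
$$
e(x)=\Big(\cos\frac xL,\sin\frac xL\Big),\qquad
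b(x)=L\Big(-\sin\frac xL,\cos\frac xL\Big).
$$
They satisfy $b'=-e$ and $L^2e'=b$. Put $\xi_*=b(0)\in\Z^2$.

Let $\cF$ be a finite set of primitive, pairwise non-parallel vectors $n\in\Z^2$, each equipped with a unit vector $\omega_n\perp n$. We require that for every unit vector $e$ there be two disjoint triples $\{n,n',n+n'\}$ in $\cF$ whose six vectors $\omega_n$ lie within $\sqrt\epsilon$ of $e$. Such a set exists because every open arc of directions contains infinitely many disjoint triples formed by Farey neighbours and their mediant.

A \emph{carrier} $\alpha$ has a centre $x_\alpha$, a slope $\tau_\alpha=\tau(x_\alpha)$, a unit direction $\omega_\alpha$ and a frequency $\xi_\alpha\in\Z^2$. There are two kinds.

The \emph{short} carriers are centred at the points $T+K(i+\frac12)\le X'+2K$, $i=0,1,\ldots$. Their frequency is a lattice point nearest to $b(x_\alpha)+\tau_\alpha\omega_\alpha$. The interval $|x-x_\alpha|\le K/2-10$ is the \emph{zone} of $\alpha$. A short carrier with $x_\alpha<X$ is called \emph{plain} and has $\omega_\alpha=e(x_\alpha)$. Every other short carrier gets a colour of its own, and a direction with $|\omega_\alpha-e(x_\alpha)|\le1/L$.

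The \emph{long} carriers of type $n\in\cF$ are centred at the points $x_\alpha\ge X'-\ell$ where $e(x_\alpha)=\omega_n$, one in each period. Those in block $j$ are coloured cyclically with $\lceil\Lambda_j^{C_1}\rceil$ new colours. Carriers of one colour have a common direction, which is close to $\omega_n$ and satisfies $j^{-3}\le\omega_\alpha\cdot n\le2j^{-3}$. Starting from a lattice point nearest to $\tau_\alpha\omega_\alpha$ and adding a multiple of $n$, we choose $\xi_\alpha$ so that
\begin{equation}\label{eq:xi}
\xi_\alpha=\tau_\alpha\omega_\alpha+O(j^3),\qquad
\big||\xi_\alpha|^2-L^2-\tau_\alpha^2\big|\le6\tau_\alpha j^{-3}.
\end{equation}

There are at most $\Lambda_j^C$ colours in the blocks up to $j$. We can therefore choose their directions $\omega_c$ successively so that, for a colour $c$ of block $j$,
\begin{equation}\label{eq:sep}
|\omega_c\pm\omega'|\ge\Lambda_j^{-C}
\end{equation}
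for all earlier directions $\omega'$, including the $\ell/K$ plain ones.

The blocks with $1000^gj_0\le j<1000^{g+1}j_0$ form the $g$th \emph{generation}. Let $N_0\le N_1\le\ldots$ be integers with $N_{g+1}\le N_g+1$. They tend to infinity so slowly that the constants $C_n$, $n\le5N_g$, met below do not exceed $1000^gj_0$. Put
$$
M_g=\big\lceil2^{1000^gj_0/N_g^3}\big\rceil,\qquad \eta_g=M_g^{-N_g}.
$$
We omit the indices $j$ and $g$ when they are clear, and we use $N=N_0$ for plain carriers. If $N_0$ is large and then $\epsilon$ is small, we have
\begin{equation}\label{eq:scales}
\Lambda_j^{N}\le M,\qquad M^{CN}\le2^{j/200},\qquad M_{g-1}^{100}\le M
\end{equation}
for $\frac12\,1000^gj_0\le j\le2\cdot1000^{g+1}j_0$.

\subsection{The potentials}

The vector potential consists of the helical part $b$, a shear $a$, and modulators $m$.

Let $S$ be a smooth odd $2\pi$-periodic function with $S(z)=z$ for $|z|\le3$. Let $\rho_0$ be smooth and $2\pi$-periodic, with mean value $1$, and equal to zero on $[-1,1]$. The shear is
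$$
a(x,y)=\rho(x)\sum_{n\in\cF}S(n\cdot y),\qquad
\rho(x)=\bar\rho\,\rho_0(x/L),\qquad\bar\rho=B/\ell .
$$
This function and its derivatives are $O(1/L)$.

To the colours $c$ of one generation we assign distinct numbers $p_c\in\{M,2M,\ldots,M^2\}$. Let $\nu_c$ be a lattice point nearest to $M^4\omega_c^\perp$, and let $\Theta_c=p_cx+\nu_c\cdot y$. Summing over all generations, we set
$$
(m_0,m_\perp)=-\sum_c2\eta\,(\sin\Theta_c,\ \omega_c\cos\Theta_c).
$$
The part coming from generations $\ge g$ is bounded by $M_g^{-1}$, together with its derivatives of order $\le N_g/5$. In particular, $m$ is smooth.

Fix a smooth function $0\le\chi\le1$, equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. Let $V_0$ be the $\ell$-periodic extension of
$$
\chi(x/2T)\,\big(\phi_0'^2-\phi_0''-|\xi_*-b(x)|^2\big).
$$
We define
$$
H_{00}=H((0,b),V_0),\qquad H_0=H((a+m_0,\,b+m_\perp),V_0).
$$
The operator in Theorem~\ref{thm:main} will be $H_0+V$ with a small real $V$.

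The function $e^{-\phi_0}e^{i\xi_*\cdot y}$ is annihilated by $H_{00}$ for $|x|\le4T$, and $a$ vanishes there. Hence
\begin{equation}\label{eq:top}
u_*=\chi(x/T)\,e^{-\phi_0(x)}e^{i\xi_*\cdot y}
\qquad\text{satisfies}\qquad \|H_0u_*\|_{10}=o(1).
\end{equation}
Fix a nonzero function $0\le\zeta\in C_0^\infty(-1,0)$. Put $\zeta_\gamma=\zeta(x-\gamma\ell)e^{i\xi_*\cdot y}$ and $\Pi=\sum_{\gamma\in\Z}\br{\zeta_\gamma,\cdot}\zeta_\gamma$. We show in Appendix~\ref{app:B} that
\begin{equation}\label{eq:gap}
H_{00}+\Pi\ge c_*,\qquad H_0+\Pi\ge c_*,
\end{equation}
with an absolute constant $c_*>0$.

\section{Local solvability}
\label{sec:loc}

Fix a point $x_*$, a slope $\tau>0$ and a frequency $\xi\in\Z^2$. Put
$$
t=x-x_*,\qquad k=\xi-b(x_*),\qquad w=k/\tau,\qquad\delta=(|k|^2-\tau^2)/2\tau .
$$
A direct computation gives
\begin{equation}\label{eq:frame}
H_0\big(e^{i\xi\cdot y-\tau t}U\big)=2\tau\,e^{i\xi\cdot y-\tau t}\big(\cL_\xi+\tau^{-1}R\big)U,
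\end{equation}
where
\begin{gather*}
\cL_\xi=\cL^0_\xi-im_0-w\cdot m_\perp,\qquad
\cL^0_\xi=\dd_x+w\cdot D+\delta-w\cdot(b-b(x_*))-ia,\\
2R=(D_x-a-m_0)^2+(D-b+b(x_*)-m_\perp)^2+V_0 .
\end{gather*}
The modulators can be removed from $\cL_\xi$ exactly. Namely, $\cL_\xi e^{\Phi_w}=e^{\Phi_w}\cL_\xi^0$ with
\begin{equation}\label{eq:Phi}
\Phi_w=\sum_{c,\pm}\kappa_c^\pm(w)e^{\pm i\Theta_c},\qquad
\kappa_c^\pm(w)=-\eta\,\frac{1\pm w\cdot\omega_c}{ip_c+w\cdot\nu_c}\,.
\end{equation}
The number $\kappa_c=\kappa_c^+(\omega_c)$ satisfies $|\kappa_c|\ge\eta M^{-2}$. The modulus of the denominator in \eqref{eq:Phi} is comparable to $p_c+M^4|w\cdot\omega_c^\perp|$. For unit $w$ we have $2(1\pm w\cdot\omega_c)=|w\pm\omega_c|^2$ and $2|w\cdot\omega_c^\perp|=|w+\omega_c||w-\omega_c|$. Consequently,
\begin{equation}\label{eq:select}
|\kappa_c^\pm(w)|\le\frac{C\eta M^{-4}}{|w\mp\omega_c|}
\qquad\text{if}\quad\big||w|-1\big|\le M^{-10}.
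\end{equation}
This is the selectivity on which the construction rests.

Divide the axis into intervals $I$ of length between $1/2$ and $1$, called \emph{windows}, with $0$, $T$ and $X'$ among the endpoints. Let $x_I$ be the midpoint of $I$ and put
$$
E_{I,\xi}=\exp\big(i\xi\cdot y-\phi(x_I)-\phi'(x_I)(x-x_I)\big),\qquad
d_I(\xi)=|\xi-b(x_I)|-\phi'(x_I).
$$
On $[T/2,3T]$ we allow either $\phi_0$ or $\phi_1$ in these formulas. In an expression $E_{I,\xi}F$ the function $F$ is supported within distance $2$ of $I$ and is called the \emph{envelope}. We call $d_I(\xi)$ the \emph{detuning}. Terms with different frequencies are summed by means of
\begin{equation}\label{eq:orth}
\Big\|\sum_\xi e^{i\xi\cdot y}F_\xi\Big\|_{L^2}^2\le C\sum_\xi\|F_\xi\|_{H^2}^2 ,
\end{equation}
which follows from the Cauchy--Schwarz inequality for Fourier coefficients.

We write $f\equiv f'$ when we have constructed a function $\tilde u$ with $f-f'=H_0\tilde u$. These functions $\tilde u$ will be added up in Section~\ref{sec:end}.

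\begin{lem}\label{lem:ell}
Let $d=d_I(\xi)$ and $\tau=\phi'(x_I)$. The constants $C$ below are absolute.

{\rm(a)} $E_{I,\xi}F\equiv E_{I,\xi}F'$, where $\|F'\|_{H^2}\le C\br{d}^{-2}\|F\|_{H^6}$. The envelope of $\tilde u$ has $H^2$ norm at most $C(1+\tau)^{-1}\br{d}^{-1}\|F\|_{H^6}$.

{\rm(b)} Let $f_\xi\in L^2(I)$. Then $\sum_\xi E_{I,\xi}f_\xi\equiv\sum_\xi E_{I,\xi}F_\xi$ up to an error of relative weighted $L^2$ norm $C/\Delta$. Here $F_\xi=0$ if $|d_I(\xi)|>\Delta$. Otherwise $F_\xi$ depends only on $x$, is supported within $1/\Delta$ of $I$, and satisfies $\|F_\xi\|_{H^n}\le C_n\Delta^n\|f_\xi\|$. The relative norm of $\tilde u$ is at most $C(1+\tau)^{-1}$.
\end{lem}

\begin{proof}
(a) For $|d|\le1$ take $F'=F$. Otherwise write $E_{I,\xi}^{-1}H_0E_{I,\xi}=P_0+P_1$, where $P_0=d(|k|+\tau)$ and $\|P_1\|_{H^{n+2}\to H^n}\le C(|k|+\tau)$ near $I$ for $n\le4$. The envelope $P_0^{-1}F-P_0^{-2}P_1F$ leaves $F'=P_0^{-2}P_1^2F$.

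(b) The operator with frozen coefficients has the symbol $P(p)=(p+i\tau)^2+|k|^2$, and
$$
|P(p)|\ge c\,(|p|+\tau+|k|)(|p|+|d|).
$$
For $|d|\le\Delta$ let $F_\xi$ be the convolution of $f_\xi$ with an even mollifier of width $1/\Delta$. Its Fourier multiplier differs from $1$ by $O(\min(1,p^2/\Delta^2))$. In both cases $U=P(D_x)^{-1}(f_\xi-F_\xi)$ satisfies
$$
(1+\tau+|k|)\|U\|+\|U'\|\le C\Delta^{-1}\|f_\xi\| .
$$
Cut $U$ off near $I$. The commutator with the cutoff and the difference between $H_0$ and the frozen operator are of first order. After summation over $\xi$ they are bounded by the $\ell^2$ norm of the left-hand sides.
\end{proof}

\section{Approximate zero modes}
\label{sec:car}

Fix a carrier $\alpha$ and use \eqref{eq:frame} with $x_*=x_\alpha$ and $\tau=\tau_\alpha$. Let $w_\alpha$ correspond to $\xi=\xi_\alpha$, and put
$$
r_\alpha=\tau_\alpha/\ln^4\tau_\alpha .
$$
We are going to define a weight $\psi$, a cutoff $\chi_\alpha$, and a function $U_\alpha\in e^{-\psi}H^n$ solving $\cL^0_{\xi_\alpha}U_\alpha=0$ on the support of $\chi_\alpha$. We also need right inverses $Q_\xi$ of $\cL_\xi^0$ on that support, bounded in $e^{-\psi}H^n$, for $|\xi-\xi_\alpha|\le Nr_\alpha$. The wave of the carrier is then
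$$
u_\alpha^0=e^{i\xi_\alpha\cdot y-\phi_1(x_\alpha)-\tau_\alpha t}\,\chi_\alpha\,e^{\Phi_{w_\alpha}}U_\alpha .
$$

\subsection{Short carriers}

Let $t_\alpha=\min(\ln\tau,L/8)$. Take $\chi_\alpha=1$ for $|t|\le t_\alpha$, $\chi_\alpha=0$ for $|t|\ge2t_\alpha$, and $\psi=3t^2/8$.

For $|t|\le L/4$ we have $w\cdot e(x)\ge7/8$. Modify $b$ outside this interval so that $-w\cdot b'\ge7/8$ everywhere. For $e^\psi\cL^0_\xi e^{-\psi}$ the left-hand side of \eqref{eq:curv} is at least $7/8-3/4-o(1)$. Lemma~\ref{lem:dbar} therefore gives $Q_\xi$ with norm at most $C_n$.

For $\xi=\xi_\alpha$ we have $|\delta|\le1$. Put
$$
G=\exp\Big(-\int_{x_\alpha}^x\big(\delta-w_\alpha\cdot(b-b(x_\alpha))\big)\Big),\qquad
U_\alpha=G+Q_{\xi_\alpha}(iaG).
$$
The second term is $O(1/L)$ in $e^{-\psi}H^n$. The leading part of $u^0_\alpha$ is thus $\chi_\alpha\Gamma_\alpha e^{-\phi_1}e^{i\xi_\alpha\cdot y}$, where
$$
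\Gamma_\alpha=e^{\phi_1(x)-\phi_1(x_\alpha)-\tau t}\,G .
$$
Since $\phi_1''\le1/2$, we have
\begin{equation}\label{eq:Gamma}
\Gamma_\alpha\le e^{-3t^2/16+|t|},\qquad\text{and}\qquad
\Gamma_\alpha\le e^{-t^2/4-\delta t+o(1)}\quad(|t|\le2K).
\end{equation}
The second relation is an equality in the zone of a plain carrier. By the choice of $j_0$,
\begin{equation}\label{eq:cut}
e^{\phi_1(x)-\phi_1(x_\alpha)-\tau t}\,e^{-\psi}\le
\begin{cases}
C&\text{on }\operatorname{supp}\chi_\alpha,\\
\tau^{-N}&\text{on the part of it where }\chi_\alpha\ne1 .
\end{cases}
\end{equation}

\subsection{Long carriers}

Let $\alpha$ have type $n$ and lie in block $j$. Put $z=n\cdot y$, $\theta=j^{-3}$ and $\theta_w=w\cdot n$. Then $\theta/2\le\theta_w\le3\theta$ for the frequencies in question. The strip $|z|\le3$ embeds in $\TT^2$, and $S(z)=z$ on it. We replace $S(z)$ by $z$ and work on the covering cylinder on which $z$ ranges over $\R$.

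Let $\rho_1,\rho_2$ be the periodic functions of zero mean with $\rho_1'=\rho-\bar\rho$ and $\rho_2'=\rho_1$. Let $\Psi_w$ be the periodic solution with zero mean in $y$ of
$$
(\dd_x+w\cdot D)\Psi_w=i\rho\sum_{n'\ne n}S(n'\cdot y).
$$
It is found by Fourier series, since $S$ has zero mean and $|w\cdot n'|\ge c$. It is $O(1/L)$ together with its derivatives. With
$$
J_w=\exp\big(iz\rho_1-\theta_w\rho_2+L^2(w\cdot e-1)+\Psi_w\big)
$$
we obtain
\begin{equation}\label{eq:model}
J_w^{-1}\cL_\xi^0J_w=\dd_x+w\cdot D-i\bar\rho z+\bar\delta,\qquad
\bar\delta=(|\xi|^2-L^2-\tau^2)/2\tau .
\end{equation}
This is the annihilation operator of a homogeneous field of strength $\bar\rho\theta_w$.

Take $w=w_\alpha$, so that $|\bar\delta|\le3\theta$ by \eqref{eq:xi}. Let $Z$ be the convolution of the indicator function of $[-2.7,2.7]$ with the Gaussian density of variance $2\theta_w/\bar\rho$. It is an entire function. Put
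\begin{equation}\label{eq:long}
U_\alpha=J_w\exp\big(i\bar\rho zt-\bar\delta t-\bar\rho\theta_wt^2/2\big)\,Z(z+i\theta_wt).
\end{equation}
Then $\cL_{\xi_\alpha}^0U_\alpha=0$, and
$$
|Z(z+i\theta_wt)|\le2\exp\Big(\frac{\bar\rho\theta_wt^2}4-\frac{\bar\rho\,(|z|-2.7)_+^2}{4\theta_w}\Big).
$$
For $|z|\le2.6$, the difference $Z(z+i\theta_wt)-1$ and its derivatives of fixed order are $O\big(\exp(\bar\rho\theta_wt^2/3-c\bar\rho/\theta)\big)$.

Take $\chi_\alpha=1$ for $|z|\le2.8$, $|t|\le1/\theta$, with support in $|z|\le3$, $|t|\le2/\theta$. Let
$$
\psi=L^2(1-\omega_\alpha\cdot e)+c_0\bar\rho\,\big(\theta t^2+\theta^{-1}\varrho(z)\big).
$$
Here $\varrho$ is smooth with bounded derivatives, positive for $|z|>2.7$, and $0\le\varrho\le(|z|-2.7)_+^2$. The first term of $\psi$ compensates the large term of $J_w$, because $L^2|w-\omega_\alpha|=o(1)$.

If the absolute constant $c_0$ is small, conjugation by the second term leaves the left-hand side of \eqref{eq:curv} for the operator \eqref{eq:model} at least $\bar\rho\theta/4$. Lemma~\ref{lem:dbar} gives $Q_\xi$. The norms of $Q_\xi$ and $U_\alpha$ in $e^{-\psi}H^n$ are at most $C_n\Lambda^{C(n+1)}$. Inequality \eqref{eq:cut} holds again, since $\phi_1''\le2\theta^2$ on the support and $\bar\rho/\theta\ge j^2$. Note that $\varpi$ is constant on the supports of all long carriers.

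\subsection{Absorption of the low frequencies of a potential}

Let $V=\sum_qV_q(x)e^{iq\cdot y}$ be $\ell$-periodic. We split it as $V=V^{<\alpha}+V^{>\alpha}$ according to whether $|q|\le r_\alpha$ or not, and set
$$
|V|_\alpha=\tau_\alpha^{-1/100}\sum_{|q|\le r_\alpha}\|V_q\|_{C^{[N/5]}} .
$$

\begin{lem}\label{lem:dress}
If $|V|_\alpha\le1$, there are functions $u_\alpha(V)$ and $R_\alpha(V)$, supported in $\operatorname{supp}\chi_\alpha$, such that $(H_0+V^{<\alpha})u_\alpha(V)=R_\alpha(V)$ and
$$
e^{\phi_1}|u_\alpha(V)-u_\alpha^0|\le\tau_\alpha^{-9/10},\qquad
e^{\phi_1}|R_\alpha(V)|\le\tau_\alpha^{-N/30}.
$$
The same powers bound the Lipschitz constants of these functions with respect to $|\cdot|_\alpha$.
\end{lem}

\begin{proof}
We work with finite formal sums $\sum_qe^{iq\cdot y}U_q$, normed by the sum of the norms of the $U_q$ in $e^{-\psi}H^n$. Let $\tilde Q$ act on the $q$th term as $\chi_\alpha e^{\Phi_w}Q_\xi e^{-\Phi_w}$, where $\xi=\xi_\alpha+q$. Define
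$$
U^{(0)}=\chi_\alpha e^{\Phi_{w_\alpha}}U_\alpha,\qquad
U^{(i+1)}=-\tau^{-1}\tilde Q\,\big(R+\tfrac12V^{<\alpha}\big)U^{(i)} .
$$
We obtain $u_\alpha(V)$ from $u_\alpha^0$ by replacing $U^{(0)}$ with the sum of the $U^{(i)}$ over $i\le[N/20]$.

Each step uses two derivatives and shifts frequencies by at most $r_\alpha$. Hence only orders $n\le N/5$ and admissible frequencies occur. The norms of $\tilde Q$, $R$ and $U^{(0)}$ are at most $C\ln^C\tau$ for a short carrier and at most $M^{CN}$ for a long one. In both cases they are below $\tau^{1/100}$. Each step therefore gains a factor $\tau^{-0.95}$.

When $\cL+\tau^{-1}(R+\frac12V^{<\alpha})$ is applied, the sum telescopes. There remain the last term and terms supported where $\chi_\alpha\ne1$. The estimates follow from \eqref{eq:frame}, \eqref{eq:cut} and the Sobolev inequality. All terms are multilinear in $V$, which gives the Lipschitz bounds.
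\end{proof}

\section{Elimination of errors by a periodic potential}
\label{sec:elim}

\subsection{Formulation of the problem}

The following proposition inverts the linearized equation approximately. On the left half of the cylinder we allow counterterms $\lambda_\gamma\zeta_\gamma$.

\begin{prop}\label{prop:lin}
There is a real-linear map $f\mapsto(\tilde u,V,\lambda,\cE f)$ on $Y_{10}$, with $V$ real and $\ell$-periodic, $\lambda=(\lambda_\gamma)_{\gamma\le0}$ square summable and $\Re\lambda_0=0$, such that
\begin{equation}\label{eq:lin}
H_0\tilde u+Vu_*+\sum_\beta V^{>\beta}u_\beta^0+\sum_{\gamma\le0}\lambda_\gamma\zeta_\gamma=f+\cE f
\end{equation}
in the sense of distributions, where $\beta$ runs over all carriers. It has the following properties.

{\rm(a)} $\|\cE f\|_{10}\le\frac12\|f\|_{10}$. For every $s>10$ there is $x(s)$ such that $1_{x>x(s)}\cE$ has norm at most $3/4$ with respect to each of the norms $\|\min(\sigma,r)^{s-10}f\|_{10}$, $r\ge1$.

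{\rm(b)} For $s\ge10$,
$$
\|\tilde u\|_{s+1/2}\le C(s)T^2\|f\|_s,\qquad
\|V^{>\beta}\|_{L^2([0,\ell]\times\TT^2)}\le C(s)\,\tau_\beta^{-s+1/20}\|f\|_s .
$$
The constant $C(10)$ is independent of $L$.

{\rm(c)} $\|V\|_\infty\le T^{-7}\|f\|_{10}$, and $|V|_\beta\le\|f\|_{10}$ for all $\beta$. If $f\in Y_s$ for all $s$, then $V$ is smooth.
\end{prop}

The proof occupies the rest of this section. The potential $V$ will be a sum of terms called \emph{controls}. A term of frequency $q$ shifts the frequency of a carrier $\beta$ to $\xi_\beta+q$. The resulting detuning in a window $I$ meeting the support of $\beta$ is
$$
d_\beta(q)=|q+\tau_\beta\omega_\beta|-\tau_\beta ,
$$
up to $O(1+|x_I-x_\beta|)$ for short $\beta$ and up to $\Lambda^C$ for long $\beta$. For a fixed direction $\omega$, the function $d=|q+\tau\omega|-\tau$ satisfies
\begin{equation}\label{eq:mono}
-\frac{\dd d}{\dd\tau}=\frac{|q|^2-d^2}{2\tau(\tau+d)}\,.
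\end{equation}
Thus $d$ is non-increasing. Where $|d|\le|q|/2$, it decreases at a rate of at least $c\min(1,|q|^2/\tau^2)$. Note also that the frequency $q$ belongs to $V^{>\beta}$ only if $\tau_\beta\le C|q|\ln^4|q|$.

\subsection{The left half and the origin}

We write $\xi=\xi_*+q$, $q=(q_1,q_2)$. In the next lemma the weight is $\phi_0$ on $[0,T+1]$.

\begin{lem}\label{lem:left}
Let $f$ be supported in $x\le T+1$, and let its modes with $q_1<0$ be supported in $x\le0$. Then
$$
f\equiv\sum_{\gamma\le0}\lambda_\gamma\zeta_\gamma+f'
$$
up to an error of relative norm $o(1)$. The function $f'$ is supported in $1\le x\le2$ and depends only on the modes of $f$ with $q_1<0$. The relative norms of $f'$ and $\lambda$ are bounded by an absolute constant, and that of $\tilde u$ by $CT$.
\end{lem}

\begin{proof}
By \eqref{eq:gap} we can solve $(H_{00}+\Pi)h=f$ on $x<3T$ with the Dirichlet condition. The solution is bounded in the form norm. This remains true with the weight $\varpi$, whose logarithmic derivative is $O(1/L)$. The modes decouple, and $\Pi h$ gives the counterterms. We cut off the modes with $q_1<0$ in $[1,2]$, which produces $f'$.

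If $q_1\ge0$, then on $[0,3T]$
$$
|\xi_*+q-b|^2-|\xi_*-b|^2\ge|q|^2-9|q|T^2/L\ge0 .
$$
By the maximum principle, the Dirichlet Green function of this mode on $[0,3T]$ is at most
$$
e^{-\phi_0(x)-\phi_0(x')}\int_0^{\min(x,x')}e^{2\phi_0}\le Ce^{\phi_0(x')-\phi_0(x)} .
$$
Hence $e^{\phi_0}|h_q|\le|h_q(0)|+C\sqrt T\,\|e^{\phi_0}f_q\|$. The Caccioppoli inequality bounds the first derivatives with a further factor $CT$. We cut these modes off in $[2T,3T-1]$, where $\phi-\phi_0\le-cT^2$.

Finally, the coefficients of $H_0-H_{00}$ are $O(1/L)$ on the left and $O(M_0^{-1})$ on $[0,3T]$. They contribute $o(1)$.
\end{proof}

We first apply Lemma~\ref{lem:left} to $1_{x<0}f$. Then we split $f'+1_{x>0}f$ into windows and modes, $\sum E_{I,\xi}f_{I,\xi}$, and apply Lemma~\ref{lem:ell}(b). At the cost of an error $C/\Delta$, we are left with the \emph{sources}
\begin{equation}\label{eq:source}
E_{I,\xi}F(x),\qquad |d_I(\xi)|\le\Delta,\qquad
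\|F\|_{H^n}\le C_n\mu,\qquad\mu=\|f_{I,\xi}\|_{L^2}.
\end{equation}

Suppose that $I\subset[0,T]$; then $|q|\le3T$. If $q_1\ge0$, we remove the source by Lemma~\ref{lem:left}. If $q_1<0$, we write the source as $V_q(x)e^{iq\cdot y}u_*$. We extend $V_q$ periodically and add the control $V_qe^{iq\cdot y}+\text{c.c.}$ to $V$. The conjugate term turns $u_*$ into a mode with $q_1>0$, which is again removed by Lemma~\ref{lem:left}.

The real part of the total coefficient $\lambda_0$ is removed by adding to $V$ the periodic extension of $(\Re\lambda_0)\,\zeta e^{\phi_0}$.

These controls do not enter $V^{>\beta}$ when $\tau_\beta\ge L$. The other carriers that they meet are centred at $T+K(i+\frac12)$. By \eqref{eq:Gamma}, the errors produced on those carriers have total norm at most $C(\Delta)e^{-K}$.

\subsection{Plain carriers}

\begin{lem}\label{lem:move}
Let $I\subset[T,X']$ and $w=(\xi-b(x_I))/\tau(x_I)$. Up to errors of total relative norm $o(1)$, the source \eqref{eq:source} is equivalent to zero if $w\cdot e(x_I)\ge3/4$. Otherwise it is equivalent to a source of the same frequency, supported in a zone at distance at most $30$ from $I$. The constants $C_n$ of the new source depend only on $\Delta$ and $n$.
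\end{lem}

\begin{proof}
Use \eqref{eq:frame} with $x_*=x_I$. Solve
$$
\big(\dd_x+\delta-w\cdot(b-b(x_I))\big)U=F/2\tau
$$
with $U=0$ on the left. In the first case $\tau U$, measured with the weight $e^{\phi_1}$, is $O(\mu e^{-t^2/10})$ for $0\le t\le2\ln T$, because $\phi_1''\le1/2$. We cut it off in $[\ln T,2\ln T]$. In the second case we cut it off on a unit interval inside a zone to the right of the source, and the derivative of the cutoff gives the new source. The terms with $a$, $m$ and $\tau^{-1}R$ are $o(1)$, and they are summed by \eqref{eq:orth}.
\end{proof}

Consider a source that has been moved to the zone of a plain carrier $\alpha$. Put $q=\xi-\xi_\alpha$ and write the source as
$$
V_q(x)e^{iq\cdot y}\cdot\Gamma_\alpha e^{-\phi_1}e^{i\xi_\alpha\cdot y}.
$$
We extend $V_q$ periodically and add $V_qe^{iq\cdot y}+\text{c.c.}$ to $V$. Acting on $u^0_\alpha$, the first term reproduces the source up to $o(1)$. Since $w\cdot e<3/4$, we have $\tau_\alpha/5\le|q|\le3\tau_\alpha$, and the angle between $-q$ and $\omega_\alpha$ is less than $\pi/2-1/3$. By \eqref{eq:mono}, among plain carriers whose centres are congruent modulo $\ell$, at most one uses a given $q$.

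We now estimate the unwanted products. A short carrier $\beta$ meets the support of $V_q$ only if $x_\beta\equiv x_\alpha+iK$ modulo $\ell$, with $|i|K\le L/4+K$. At corresponding points, \eqref{eq:Gamma} gives
\begin{equation}\label{eq:ratio}
\Gamma_\beta/\Gamma_\alpha\le Ce^{-|i|K}\qquad(i\ne0),
\end{equation}
with an absolute $C$. Indeed, for $|i|=1$ and $|t|\le K/2-10$ the exponent is at most $-\frac14((K-|t|)^2-t^2)+K+o(1)\le-4K+o(1)$. For $|i|\ge2$ the first inequality in \eqref{eq:Gamma} suffices. For $i=0$ and coloured $\beta$ the ratio is at most $e^{-t^2/4+2|t|+o(1)}\le C$, since $\phi_1''=o(1)$ in the zone of $\beta$. Derivatives, and the difference between $d_I$ and $d_\beta$, cost a factor $(K\br{i})^C$.

The angle between $\omega_\beta$ and $\omega_\alpha$ is at most $1/4+o(1)$, so $q\cdot\omega_\beta\le-c|q|$. Hence $d_\beta(-q)\ge c|q|$, and $|d_\beta(q)|\ge c|q|$ unless $\tau_\beta$ is comparable to $\tau_\alpha$. For fixed $i$ the slopes of plain carriers are spaced by $\ell/2$. By \eqref{eq:mono}, the sum
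$$
\sum_{\beta,\pm}(\tau_\beta/\tau_\alpha)^{10}\br{d_\beta(\pm q)}^{-2}
$$
over the plain $\beta$ with this $i$ and with $r_\beta<|q|$ is therefore bounded by an absolute constant. For $i=0$ it is $o(1)$ once the intended term is omitted. For a coloured short $\beta$ each single term is bounded in the same way.

The weight $\varpi$ costs at most $e^{\sqrt K}$. For $i=0$ and coloured $\beta$ it gains $e^{-\sqrt K}$. It gains a further $e^{-\ell}$ in each later period, until it reaches $\Lambda_{j_0}^{-C_2}$. Since there are at most $j_0^4$ coloured short carriers, these later periods contribute $o(1)$.

We apply Lemma~\ref{lem:ell}(a) to each product. For fixed $i$ we sum by the Schur test and \eqref{eq:orth}, noting that the products belonging to different $\beta$ have disjoint supports. Then we sum over $i$. The errors produced on short carriers have total norm at most
\begin{equation}\label{eq:plain}
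C(\Delta)K^Ce^{-\sqrt K}+o(1).
\end{equation}

The products with $u_*$ contribute $o(1)$. Indeed, for $x_\alpha\le4T$ the control is supported in $x\ge T+10$, where $e^{\phi_1}|u_*|\le e^{-4T}$. For controls from later periods the detuning is at least $c\tau_\alpha$, and Lemma~\ref{lem:ell}(a) applies. The products with long carriers are estimated at the end of the next subsection.

\subsection{Coloured carriers}

Fix a carrier $\alpha$ with colour $c$, in block $j$ and generation $g$. For any carrier $\beta$, let $u_\beta^\flat$ denote $u^0_\beta$ with the generations $\ge g$ omitted from $\Phi$. The controls attached to $\alpha$ are sums of terms $V_++V_-$, where
\begin{equation}\label{eq:control}
V_+=\kappa_c^{-1}e^{-i\Theta_c}v(x)e^{iq\cdot y},\qquad V_-=\overline{V_+}\,.
\end{equation}
The function $v$ is $\ell$-periodic and is supported near one window in each period. We shall always have
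\begin{equation}\label{eq:vq}
\begin{gathered}
\|v\|_{H^n}\le\Lambda^{C(n+1)}\mu\quad(n\le5N),\\
|q|\le3\tau_\alpha,\qquad q\cdot\omega_c\le-c'\tau_\alpha,\qquad|d_\alpha(q)|\le\Lambda^C,
\end{gathered}
\end{equation}
with $c'>0$ independent of $L$.

\begin{lem}\label{lem:select}
Let $\beta$ be a carrier for which $V_\pm$ is part of $V^{>\beta}$. In each period,
$$
V_\pm u_\beta^0\equiv
\begin{cases}
ve^{iq\cdot y}u_\beta^\flat&\text{for the upper sign, if $\beta$ has colour $c$},\\
0&\text{otherwise},
\end{cases}
$$
up to an error of frequency $\xi_\beta\pm q$ whose envelope has $H^2$ norm at most $M^{-1}\mu\br{d_\beta(\pm q)}^{-1}$.
\end{lem}

\begin{proof}
We regard $e^{\mp i\Theta_c}$ as a part of the envelope. If $|d_\beta(\pm q)|\ge\tau_\alpha^{1/2}$, then Lemma~\ref{lem:ell}(a) and \eqref{eq:scales} reduce both sides to admissible errors.

Assume the contrary. Then $\tau_\alpha/C\le\tau_\beta\le C\tau_\alpha\ln^4\tau_\alpha$. Use \eqref{eq:frame} with $x_*=x_\beta$, $\tau=\tau_\beta$ and $\xi=\xi_\beta\pm q$. We have
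$$
w=w_\beta\pm q/\tau_\beta,\qquad|w|=1+O(\tau^{-1/2}).
$$

Let $\Phi^\sharp_w$ be the part of $\Phi_w$ coming from generations $\ge g$. Then $\cL_\xi e^{\Phi^\sharp_w}=e^{\Phi^\sharp_w}\cL_\xi^\flat$, where $\cL^\flat_\xi$ contains only the earlier modulators. Let $G$ be the envelope of $u_\beta^\flat$, multiplied by $\kappa_c^{-1}v$ or its conjugate. The envelope of $V_\pm u_\beta^0$ is $e^{\mp i\Theta_c}e^{\Phi^\sharp_{w_\beta}}G$. Expanding $\exp(\Phi^\sharp_{w_\beta}-\Phi^\sharp_w)$, we write it as
\begin{equation}\label{eq:expand}
e^{\Phi_w^\sharp}e^{\mp i\Theta_c}G\,
\Big(1+\sum_{\tilde c,\,\iota=\pm}\big(\kappa_{\tilde c}^\iota(w_\beta)-\kappa_{\tilde c}^\iota(w)\big)e^{\iota i\Theta_{\tilde c}}\Big)
+O(\eta M^C\mu).
\end{equation}
Here $\tilde c$ runs over generation $g$, and the remainder is estimated in $H^6$.

Apart from the common factor $e^{\Phi^\sharp_w}$, all terms but one have the form $e^{i(px+\nu\cdot y)}G$ with $|p|\ge M$ and a bounded coefficient. Now
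$$
\cL^\flat_\xi\,e^{i(px+\nu\cdot y)}=e^{i(px+\nu\cdot y)}(P+\cL'),\qquad
P=ip+w\cdot\nu+\delta,\qquad\cL'=\cL_\xi^\flat-\delta,
$$
and $|P|\ge M$. We solve for such a term by the sum
$$
\sum_{i<4N}P^{-i-1}(-\cL')^iG .
$$
By \eqref{eq:scales} and \eqref{eq:vq}, each derivative and each application of $\cL'$ costs at most $M^{1/4}$. The remainder is therefore $O(\eta M^C\mu)$ in $H^6$. The contribution of $\tau^{-1}R$ is smaller still.

The remaining term has the coefficient $\kappa_c^\pm(w_\beta)-\kappa_c^\pm(w)$. From \eqref{eq:vq} we get
$$
\mp(w\mp\omega_c)\cdot\omega_c=1\mp w_\beta\cdot\omega_c-q\cdot\omega_c/\tau_\beta\ge\Lambda^{-6}.
$$
By \eqref{eq:select}, $|\kappa_c^\pm(w)|\le\Lambda^CM^{-2}|\kappa_c|$. By \eqref{eq:sep} the same bound holds for $\kappa_c^\pm(w_\beta)$, unless the sign is the upper one and $\beta$ has colour $c$. In that case $\kappa_c^+(w_\beta)=\kappa_c(1+O(M^{-2}))$.

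All errors are thus $O(\Lambda^CM^{-2}\mu)$ in $H^6$. Lemma~\ref{lem:ell}(a) supplies the factor $\br{d_\beta}^{-1}$.
\end{proof}

\begin{lem}\label{lem:sum}
Suppose that each source gives rise to at most $\Lambda^C$ terms \eqref{eq:control}, with $|q-\xi+\xi_\alpha|\le\Lambda$, attached to carriers within distance $\ell$ of it. Suppose that each term from block $j$ produces on the carriers $\beta$, in each period, errors of frequency $\xi_\beta\pm q$ with envelopes of $H^2$ norm at most $\vartheta\mu\br{d_\beta(\pm q)}^{-1}$. Then the sum of these errors has norm at most $\vartheta\Lambda_j^C\|f\|_{10}$.

If every term acts only on long carriers of its own colour, the exponent $C$ is independent of $C_1$ and $C_2$.
\end{lem}

\begin{proof}
The slopes of the relevant carriers of one direction are spaced by at least $\Lambda^{-7}$. By \eqref{eq:mono}, the sum of $\br{d_\beta(\pm q)}^{-2}$ over these carriers is at most $\Lambda^C$. For the same reason a given $q$ occurs in at most $\Lambda^C$ terms of one colour. At most $\Lambda^C$ carriers overlap at a point, and each of them meets at most $\Lambda^C$ periods. These exponents are absolute.

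The number of directions and the ratio of the weights $\sigma^{10}\varpi$ are at most $\Lambda^C$ as well. Neither enters when each term stays within its own colour, where the weights are comparable. The assertion now follows from the Cauchy--Schwarz inequality and \eqref{eq:orth}.
\end{proof}

It remains to choose the functions $v$.

\medskip
\noindent\emph{Sources in the zone of a short carrier.} We take $q=\xi-\xi_\alpha$ and define $v$ as we defined $V_q$ for a plain carrier. Then \eqref{eq:vq} holds, and $ve^{iq\cdot y}u_\alpha^\flat$ reproduces the source up to $o(1)$. No other carrier has this colour.

\medskip
\noindent\emph{Sources with $I\subset[X',\infty)$.} Put $k=\xi-b(x_I)$. The vectors of $\cF$ are pairwise non-parallel. Hence one of the two triples associated with $e(x_I)$ satisfies
\begin{equation}\label{eq:trans}
|n\cdot k|\ge c(\cF)|k|\qquad\text{for all three of its vectors }n.
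\end{equation}
The three sets $\dist(n\cdot y,2\pi\Z)<2.6$ cover $\TT^2$. Indeed, if $n\cdot y$ and $n'\cdot y$ are both within $0.55$ of $\pi$ modulo $2\pi$, then $(n+n')\cdot y$ is within $1.1$ of $2\pi\Z$. Let $\chi_n(y)$ be a subordinate partition of unity.

The part $E_{I,\xi}F\chi_n$ of the source is assigned to the nearest long carrier $\alpha$ of type $n$. Write $u_\alpha^\flat=E_{I,\xi_\alpha}U$ near $I$. There $L^2(1-\omega_\alpha\cdot e)\le2\epsilon L^2$. By \eqref{eq:long}, the derivatives of $\chi_n/U$ with respect to $y$, up to order $N_0/10$, are bounded by $C\Lambda^2$. Each derivative with respect to $x$ costs at most $CL$.

Expand $F\chi_n/U$ in a Fourier series in $y$, and keep the terms $v(x)e^{iq'\cdot y}$ with $|q'|\le\Lambda$. Each of them gives a term \eqref{eq:control} with $q=\xi-\xi_\alpha+q'$. Conditions \eqref{eq:vq} hold, with one qualification: beyond order $N_0/10$, the earlier modulators in $U$ may cost an extra factor $M_{g-1}^5$ per derivative. The allowance $M^{1/4}$ in the proof of Lemma~\ref{lem:select} covers this. The discarded Fourier tail is $O(\Lambda^{C-N_0/20}\mu)$ in $H^6$. We may therefore ignore it when computing the sum of the terms $ve^{iq\cdot y}u_\alpha^\flat$.

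Near $I$ this sum equals $E_{I,\xi}F\chi_n$, as required. Consider it near $I+\gamma\ell$, $\gamma\ne0$. The periodic factors in \eqref{eq:long} cancel, and $\bar\rho\ell=B$. So the sum has the form
$$
E_{I+\gamma\ell,\,\xi+\gamma Bn}F_\gamma,\qquad\|F_\gamma\|_{H^6}\le C(\cF,\Delta)\mu .
$$
In other words, the shear shifts the frequency by $Bn$ in each period. By \eqref{eq:trans}, the detuning of this term is at least $\frac12c(\cF)B|\gamma|$ in modulus when $B$ is large. Lemma~\ref{lem:ell}(a) and \eqref{eq:orth} reduce all these terms to an error of total norm
\begin{equation}\label{eq:shear}
C(\cF,\Delta)\sum_{\gamma\ne0}(B\gamma)^{-2}\le C(\cF,\Delta)B^{-2}.
\end{equation}

\medskip
\noindent\emph{The remaining products.} Let $\beta\ne\alpha$ have the same colour as $\alpha$. Then $|\tau_\beta-\tau_\alpha|\ge\Lambda^{C_1-6}$, and \eqref{eq:mono} gives $|d_\beta(q)|\ge\Lambda^{C_1-7}$. We apply Lemma~\ref{lem:ell}(a) to $ve^{iq\cdot y}u^\flat_\beta$. The last assertion of Lemma~\ref{lem:sum} then bounds the resulting errors by $\Lambda_j^{C-C_1}$ with an absolute $C$. We fix $C_1$ so that this is at most $\Lambda_j^{-2}$.

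The errors in Lemma~\ref{lem:select} add up to at most $M^{-1}\Lambda_j^C\le\Lambda_j^{-2}$. The same bound holds for the discarded Fourier tails. It also holds for the products with $u_*$, whose detuning is at least $c\tau_\alpha$. Finally, $\sum_j\Lambda_j^{-2}=o(1)$.

There remain the products of plain controls with long carriers. Only frequencies $|q|\ge c\,2^{j_0}j_0^{-4}$ are involved. Lemma~\ref{lem:ell}(a) and the proof of Lemma~\ref{lem:sum} apply with $j=j_0$. This time the weight $\varpi$ gives a gain $\Lambda_{j_0}^{-C_2}$. The bound is $\Lambda_{j_0}^{C-C_2}$ with $C$ independent of $C_2$, and we fix $C_2$ so that it is $o(1)$.

\subsection{End of the proof of Proposition \ref{prop:lin}}
\label{sec:end}

Let $V$ be the sum of all controls. Let $\tilde u$ and $\cE f$ be the sums, with the appropriate signs, of all solutions and all errors obtained above. Then \eqref{eq:lin} holds, and by \eqref{eq:plain} and \eqref{eq:shear}
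$$
\|\cE\|\le\frac C\Delta+\frac{C(\cF,\Delta)}{B^2}+C(\Delta)K^Ce^{-\sqrt K}+o(1).
$$
We choose $\Delta$, $B$, $K$ and $L$ in this order so that the sum is at most $1/2$.

An error at slope $\tau$ comes only from parts of $f$ at slopes $\ge c\tau/\ln^4\tau$. For large $x$, therefore, only long carriers in distant blocks matter. The errors of Lemma~\ref{lem:ell}(b) and of \eqref{eq:shear} connect slopes whose ratio tends to $1$, so the additional weight in (a) does not affect them in the limit. The errors within one colour are multiplied by at most $4^s$. The others are multiplied by at most $(Cj^4)^s$, and $M^{-1}\Lambda_j^C(Cj^4)^s\le\Lambda_j^{-2}$ for large $j$ because $N_g\to\infty$. This proves (a).

Every solution constructed for a source in $x>T$ carries a factor $\tau^{-1}$ or better. Those given by Lemma~\ref{lem:ell}(a) carry also $\br{d}^{-1}$, which is square summable over the carriers as before. In the second case of Lemma~\ref{lem:select}, at most $\Lambda^C\tau^{1/2}$ carriers occur for a given $q$. Their solutions add up to at most $M^{CN}\tau^{-3/4}\le\tau^{-2/3}$. Together with Lemma~\ref{lem:left}, this gives the bound on $\tilde u$.

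A control coming from a window $I$ has $y$-frequencies at most $C\sigma(x_I)$. Its $H^n$ norm in $x$ is at most $C_n\mu$ in the uncoloured case, and at most $C_nM^{N+C(n+1)}\mu$ in the coloured case. A given frequency occurs at a given point of the period in at most $C$, respectively $\Lambda^C$, controls. With \eqref{eq:scales} this gives the bound on $V^{>\beta}$.

There are $O(r\ln^6r)$ windows in $x>0$ with $\sigma\le r$, and $O(r^2)$ frequencies for each of them. Moreover, $V^{<\beta}$ contains no controls of a generation later than that of $\beta$, and no coloured controls if $\beta$ is plain. The Cauchy--Schwarz inequality now gives the two bounds in (c). Each derivative of a control costs at most $C\sigma$, so $V$ is smooth if $f\in Y_s$ for all $s$. \qed

\section{Zero modes}
\label{sec:zero}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $\|f\|_{10}\le1$ take $\tilde u$, $V$, $\lambda$ from Proposition~\ref{prop:lin} and put
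$$
u=u_*+\sum_\alpha u_\alpha(V)+\tilde u .
$$
By Lemma~\ref{lem:dress} and \eqref{eq:lin},
\begin{equation}\label{eq:total}
(H_0+V)u+\sum_{\gamma\le0}\lambda_\gamma\zeta_\gamma=f+\cE f+\cN(f),
\end{equation}
where
$$
\cN(f)=H_0u_*+V\tilde u+\sum_\alpha R_\alpha(V)+\sum_\alpha V^{>\alpha}\big(u_\alpha(V)-u_\alpha^0\big).
$$
The theorem follows from four claims.

\medskip
\noindent(A) \emph{The right-hand side of \eqref{eq:total} vanishes for some $f$ with $\|f\|_{10}\le1$.}
\medskip

There are $O(\tau\ln^6\tau)$ carriers with slope at most $\tau$. Their lengths and their overlap are bounded by powers of $\ln\tau$. In $Y_{s+1/4}$, the $\alpha$th term of the last sum has norm at most $C(s)\tau_\alpha^{-0.59}\|f\|_s$, since $\frac14+\frac1{20}-\frac9{10}=-0.6$. These numbers are square summable, and $\tau_\alpha\ge T/2$. Hence the last sum has norm at most $C(s)T^{-1/20}\|f\|_s$ in $Y_{s+1/4}$.

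Next, $\|V\tilde u\|_{s+1/2}\le C(s)T^{-5}\|f\|_s$. The sum of the $R_\alpha$ is $o(1)$ in $Y_{10}$, and so is $H_0u_*$ by \eqref{eq:top}. The same estimates hold for differences. Thus both the norm and the Lipschitz constant of $\cN$ on the unit ball of $Y_{10}$ are $o(1)$. The map $f\mapsto-\cE f-\cN(f)$ is therefore a contraction of this ball, and we take its fixed point.

\medskip
\noindent(B) \emph{The potential $V$ is smooth.}
\medskip

Suppose that $f\in Y_s$ and put $s'=s+\frac14$. Since $N_g\to\infty$, the sum of the $R_\alpha$ belongs to every $Y_{s'}$. The estimates in (A) then show that $\cN(f)\in Y_{s'}$. Apply Proposition~\ref{prop:lin}(a) to the equation $f=-\cE f-\cN(f)$. This gives
$$
\tfrac14\|\min(\sigma,r)^{s'-10}f\|_{10}\le\|1_{x\le x(s')}f\|_{s'}+\|\cN(f)\|_{s'} .
$$
Letting $r\to\infty$ we get $f\in Y_{s'}$. By induction $f$ lies in all the spaces $Y_s$, and $V$ is smooth by Proposition~\ref{prop:lin}(c).

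\medskip
\noindent(C) \emph{All the counterterms vanish.}
\medskip

Put $H=H_0+V$. We have $u\in L^2(\Xi)$ and $Hu=-\sum\lambda_\gamma\zeta_\gamma\in L^2(\Xi)$, so $u$ is in the domain of $H$. Let $u^\gamma=u(\cdot-\gamma\ell)$, and let the scalar product be antilinear in its first argument. Since $H$ is symmetric and periodic, $\br{u^{-\gamma},Hu}$ is the complex conjugate of $\br{u^\gamma,Hu}$. Therefore the function
$$
-\sum_\gamma\br{u^\gamma,Hu}e^{i\gamma k}=\lambda(k)p(k)
$$
is real, where
$$
\lambda(k)=\sum_{\gamma\le0}\lambda_\gamma e^{i\gamma k},\qquad
p(k)=\sum_\gamma\br{u,\zeta_\gamma}e^{-i\gamma k}.
$$

The number $p_*=\br{u_*,\zeta_0}$ is positive and independent of $L$. Owing to the weights $\varpi$ and $e^\phi$, we have $\sum_\gamma|\br{u-u_*,\zeta_\gamma}|=o(1)$. Thus $|p(k)/p_*-1|\le1/2$, and in particular $u\ne0$. The reality of $\lambda p$ now gives $|\Im\lambda(k)|\le\frac12|\lambda(k)|$ almost everywhere.

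On the other hand, the Fourier series of $\lambda$ is one-sided and $\Re\lambda_0=0$. By the Parseval identity, $\|\Im\lambda\|_{L^2}^2\ge\frac12\|\lambda\|_{L^2}^2$. Hence $\lambda=0$ and $Hu=0$. The stated decay of $u$ follows from $\phi(x)\ge cx^2/\ln^6x$ for large $x$.

\medskip
\noindent(D) \emph{The flat band is the lowest one, and it is isolated.}
\medskip

By \eqref{eq:gap} and Proposition~\ref{prop:lin}(c), $H+\Pi\ge c_*/2$. The operator $\Pi$ is periodic and has rank one in each Floquet fibre. Therefore $E_2(k)\ge c_*/2$ for all $k$. Since zero is an eigenvalue of $H$, the function $E_1$ vanishes on a set of positive measure. It is continuous, and it is real-analytic wherever it is below $c_*/2$. Hence it vanishes identically.
\end{proof}

\appendix

\section{A right inverse for operators of Cauchy--Riemann type}
\label{app:A}

\begin{lem}\label{lem:dbar}
Let $\cL=\dd_x+w\cdot D+h$ act on $\R\times Y$, where $Y$ is a flat torus or cylinder and $w$ is a real vector. Suppose that $h$ is smooth, that its derivatives of orders $1,\ldots,n+1$ are bounded by $P\ge1$, and that
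\begin{equation}\label{eq:curv}
\dd_x\Re h-w\cdot\nabla_y\Im h\ge1/P .
\end{equation}
Then $\cL$ has a right inverse $Q$, independent of $n$, with $\|Q\|_{H^n\to H^n}\le C_nP^{2n+1}$. Passing from $\cL$ to $e^\psi\cL e^{-\psi}$, with $\psi$ real, decreases the left-hand side of \eqref{eq:curv} by $\dd_x^2\psi+(w\cdot\nabla_y)^2\psi$.
\end{lem}

\begin{proof}
The commutator $\cL\cL^*-\cL^*\cL$ is twice the left-hand side of \eqref{eq:curv}. Hence $\|\cL^*v\|^2\ge2P^{-1}\|v\|^2$ for $v\in C_0^\infty$. Cutting off and mollifying extends this to the domain of $\cL^*$. Thus $Q=\cL^*(\cL\cL^*)^{-1}$ is a right inverse with $\|Q\|\le\sqrt P$.

A translation of the coefficient $h$ changes $\cL$ by a bounded operator. Denoting derivatives with respect to the translation by primes, we have
\begin{align*}
Q'&=-Q\cL'Q+(1-Q\cL)\cL'^*Q^*Q,\\
(Q\cL)'&=(1-Q\cL)\cL'^*Q^*+Q\cL'(1-Q\cL),
\end{align*}
where $Q\cL$ extends to an orthogonal projection. By induction, the $n$-fold commutators of $Q$ with derivatives are bounded by $C_nP^{2n+1}$. This gives the estimate. The last assertion is a direct computation.
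\end{proof}

\section{The spectral gap}
\label{app:B}

\begin{lem}
Inequalities \eqref{eq:gap} hold for all large $L$.
\end{lem}

\begin{proof}
We have $\phi_0'^2-\phi_0''=x^2+W$, where
$$
W=-\frac1{4(1+x^2)}-\frac5{4(1+x^2)^2}
$$
is even and strictly increasing in $|x|$. Consider the operators
$$
h_q=D_x^2+(x+q_1)^2+q_2^2+W,\qquad q\in\Z^2 .
$$
The ground state of $h_0$ is $e^{-\phi_0}$, with energy zero. Therefore $h_0$ becomes strictly positive after adding a positive multiple of $\br{\zeta,\cdot}\zeta$. For $q\ne0$ the operator $h_q$ is strictly positive. This is clear if $q_1=0$, and for $q_1\ne0$ it follows from the strict symmetric rearrangement inequality. Its lowest eigenvalue has lower limit at least $1$ as $|q|\to\infty$. Hence all these operators have a common positive lower bound.

The operator $H_{00}$ is the direct sum of the operators $D_x^2+|\xi-b|^2+V_0$. We localize them by the IMS formula to the intervals $|x-\gamma\ell|\le r$ and to intervals of length $r$ at distance at least $r/2$ from $\ell\Z$. The localization error is $O(r^{-2})$.

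If $|\xi-b|\ge2$ on an interval, the potential is at least $2$ there. Otherwise $\xi-b$ is bounded on it, and up to $o(1)$ it is an affine function with unit derivative. On the interval around $\gamma\ell$ the operator is then $h_q+o(1)$, with $q=\xi-\xi_*$. On the other intervals it is bounded below by $1-O(r^{-2})-o(1)$, by comparison with the harmonic oscillator. Choosing $r$ and then $L$ large, we get the inequality for $H_{00}$.

The difference $H_0-H_{00}$ is a form perturbation of $H_{00}+\Pi$ with relative bound $o(1)$. This gives the inequality for $H_0$, after decreasing $c_*$.
\end{proof}

\end{document}
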